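\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\St}{\mathrm{St}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remk}{Remark}

\begin{document}

\title{Generating finite simple groups by two Sylow subgroups}
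\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite nonabelian simple group and let $r$ and $s$ be prime divisors of $|G|$, possibly equal. We show that some Sylow $r$-subgroup and some Sylow $s$-subgroup together generate $G$. This proves a conjecture of Breuer and Guralnick, which Burness and Guralnick had established for $r=2$. The main tool is an extension of Gow's theorem on products of regular semisimple classes to classes that are far from regular.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a finite nonabelian simple group. A theorem of Aschbacher and Guralnick \cite{AG} provides a prime $r$ such that two Sylow $r$-subgroups generate $G$, and Guralnick \cite{Gur} showed that $r=2$ always works. In their study of generation by a $\pi$-subgroup and a $\pi'$-subgroup, Breuer and Guralnick \cite{BrG} conjectured that the primes can be prescribed freely: for all prime divisors $r,s$ of $|G|$, there should be a Sylow $r$-subgroup and a Sylow $s$-subgroup that generate $G$.

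Several cases are known. Breuer and Guralnick settled the alternating and sporadic groups \cite[Sections 6 and 7]{BrG}, as well as the groups of Lie type in characteristic $r$ \cite[Proposition 2.3]{BrG}. Burness, Gerhardt and Guralnick \cite{BGG} showed that each fixed pair $(r,s)$ admits at most finitely many counterexamples. Burness and Guralnick \cite{BuG} then proved that a simple group of Lie type is generated by a Sylow $2$-subgroup and a suitable conjugate of any nontrivial element, and they deduced the conjecture for $r=2$. This leaves the groups of Lie type with $r$ and $s$ both odd and different from the characteristic.

In this paper we prove the conjecture in full.

\begin{theorem}\label{t:main}
Let $G$ be a finite nonabelian simple group and let $r$ and $s$ be prime divisors of $|G|$, not necessarily distinct. Then $G=\la R,S\ra$ for some Sylow $r$-subgroup $R$ and some Sylow $s$-subgroup $S$ of $G$.
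\end{theorem}

\begin{corol}\label{c:main}
If $R$ is any nontrivial Sylow subgroup of a finite nonabelian simple group $G$, then $G=\la R,R^g\ra$ for some $g\in G$.
\end{corol}

\begin{remk}\label{r:main}
We make three comments on Theorem \ref{t:main}.
\begin{itemize}
\item[(a)] The finiteness result in \cite{BGG} does not reduce the conjecture to a finite problem, because $r$ and $s$ may grow with $G$. In that situation both Sylow subgroups may be cyclic of prime order.
\item[(b)] For odd $r$ one cannot replace $S$ by a conjugate of an arbitrary nontrivial element; see \cite[Remark 1(d)]{BuG}. So the main theorem of \cite{BuG} does not carry over verbatim to odd primes, and it is \cite[Corollary 2]{BuG} that we extend.
\item[(c)] We quote the known cases listed above, and we use published results on maximal subgroups that depend on the classification of finite simple groups. No new machine computation is needed.
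\end{itemize}
\end{remk}

The proof combines two methods. The first is probabilistic. For a maximal subgroup $M$ of $G$, let $n(M,R)$ be the number of conjugates of $M$ containing $R$, and set
\begin{equation}\label{e:sigma}
\sigma(r)=\sum_M\frac{n(M,R)^2}{|G:M|},
\end{equation}
where $M$ runs over representatives of the classes of maximal subgroups. Theorem \ref{t:main} holds whenever $\sigma(r)\sigma(s)<1$, so the two primes can be studied separately. We treat the symplectic and odd dimensional orthogonal groups in this way.

For the other families we choose an element $z$ with few maximal overgroups and we write it as the product of an $r$-element and an $s$-element. A theorem of Gow \cite{Gow} states that, in a simple group of Lie type, a product of two regular semisimple classes contains every nontrivial semisimple element (see \cite{GT} for other extensions). It is applied to generation problems in \cite{GM2}, and to the groups $\mathrm{L}_n(3)$ in \cite{BuG}. However, a Sylow subgroup need not contain a regular element: it may centralize half of the natural module. We get around this with the following result, where $\mu(x)$ is the largest multiplicity of an eigenvalue of $x$ on the natural module.

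\begin{theorem}\label{t:gow}
Let $x,y,z\in G$ be semisimple, with $z$ regular, and assume that either
\begin{itemize}
\item[{\rm (i)}] $G=\SL_n^\e(q)$ and $\mu(x)+\mu(y)\le n-1$; or
\item[{\rm (ii)}] $G=\Omega_n^\e(q)$ with $n\ge 8$ even, $x$ and $y$ have odd order, and $\mu(x)+\mu(y)\le n-3$.
\end{itemize}
Then $z\in x^Gy^G$.
\end{theorem}

As in Gow's proof, the point is that the Steinberg character dominates the Frobenius formula $p$-adically, where $p$ is the characteristic. To show this we bound the $p$-adic valuations of character values from below. The bound is a $p$-adic counterpart of the estimates for $|\chi(x)|$ due to Bezrukavnikov, Liebeck, Shalev and Tiep \cite{BLST}, and our invariant $\alpha(x)$ is modelled on theirs. The $p$-adic version is effective over every field.

\section{Preliminaries}\label{s:prel}

We follow the notation of \cite{KL}, and logarithms are to base $2$. By the results recalled above, we assume from now on that $G$ is of Lie type over $\mathbb{F}_q$ in characteristic $p$, that $G$ is not isomorphic to an alternating group, and that \emph{$r$ and $s$ are odd and different from $p$}. If $G$ has two characteristics, we exclude both. We regard $G_2(2)'$ and ${}^2G_2(3)'$ as classical groups, and we replace $G$ by a quasisimple cover when convenient.

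Throughout, $R$ and $S$ denote Sylow subgroups for $r$ and $s$, and $H=\la R,S\ra$. We often use the following observation without comment: $H$ has no nontrivial quotient of order prime to $rs$. In particular, it has no subgroup of index $2$.

If $R\le M$, then \cite[Lemma 2.2]{BuG} gives
\begin{equation}\label{e:count}
n(M,R)=|N_G(R):N_M(R)|\le |N_G(R):R|.
\end{equation}

\begin{lem}\label{l:sigma}
If $\sigma(r)\sigma(s)<1$, then $G=\la R,S^g\ra$ for some $g\in G$.
\end{lem}

\begin{proof}
A random conjugate of $S$ lies in a given conjugate of $M$ with probability $n(M,S)/|G:M|$. So the probability that $\la R,S^g\ra\ne G$ is at most $\sum_M n(M,R)n(M,S)/|G:M|$. By the Cauchy--Schwarz inequality, this is at most $(\sigma(r)\sigma(s))^{1/2}$.
\end{proof}

\begin{table}[h]
\small
\[
\begin{array}{llll}\hline
G & r & \mbox{indices} & n_0\\ \hline
\mathrm{L}_2(11)&3&11^2,55&2\\
\mathrm{L}_3(4)&3,5,7&21^2,56^3,120^3,280&2\\
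\mathrm{U}_3(3)&7&36&1\\
\mathrm{U}_3(5)&3,7&50^3,175^3&2\\
\mathrm{U}_4(2)&5&27,36&2\\
\mathrm{U}_4(3)&5,7&112,126^2,162^2,540,567^2,1296^4,4536^2&2\\
\mathrm{U}_5(2)&3,5,11&176,297,1408,3520,20736&6\\
\mathrm{U}_6(2)&5,7,11&672,693,891,1408^3,6237,6336^3,20736^3,59136,228096&6\\
\Omega_8^+(2)&7&120^3,135^3,960^3&2\\
G_2(3)&7,13&351^2,378^2,2808,3159,3888&6\\
G_2(4)&3,5,7,13&416,2016,2080,20800,69888,230400&9\\
{}^2F_4(2)'&3,5,13&1600^2,2304,14976&8\\
F_4(2)&5,17&69888^2,3168256^2,92123136&96\\ \hline
\end{array}
\]
\caption{Some small groups}\label{tab:small}
\end{table}

\begin{lem}\label{l:small}
We have $\sigma(r)<1$ if $(G,r)$ appears in Table \ref{tab:small}, or if $(G,r)=(\mathrm{L}_2(7),3)$.
\end{lem}

\begin{proof}
The table lists the indices of the maximal subgroups that contain a Sylow subgroup for one of the given primes. Exponents count conjugacy classes. The last column is an upper bound $n_0$ on $n(M,R)$, obtained from \eqref{e:count}. The data come from \cite{Atlas}, and from \cite{NW} for $F_4(2)$. In each row, $n_0^2\sum|G:M|^{-1}<1$. For $\mathrm{L}_2(7)$ we have $\sigma(3)=2/7+4/8$.
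\end{proof}

\section{Products of semisimple classes}\label{s:prod}

In this section $G=\bG^F$, where $\bG$ is connected reductive, its derived subgroup $\bG'$ is simple and simply connected, and $F$ is a Steinberg endomorphism. Let $v$ be an extension of the $p$-adic valuation to the algebraic numbers, with $v(q)=1$. A \emph{Steinberg twist} is the product of the Steinberg character $\St$ with a linear character of $G/\bG'^F$. The first lemma is Gow's argument \cite{Gow}.

\begin{lem}\label{l:gow}
Let $x,y,z\in\bG'^F$ be semisimple, with $z$ regular. Suppose that every $\chi\in\Irr(G)$ that is not a Steinberg twist and does not vanish at $z$ satisfies
\begin{equation}\label{e:gow}
v(\chi(x))+v(\chi(y))-v(\chi(1))>v(|C_G(x)|)+v(|C_G(y)|)-v(|G|).
\end{equation}
Then $z\in x^Gy^G$.
\end{lem}

\begin{proof}
We must show that $\sum_\chi\chi(x)\chi(y)\chi(z^{-1})/\chi(1)\ne0$. We have $\St(g)=\pm|C_G(g)|_p$ for semisimple $g$. The Steinberg twists give equal terms and their number is prime to $p$. So the valuation of their total is the right hand side of \eqref{e:gow}. All other terms have larger valuation.
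\end{proof}

Since character values are algebraic integers, \eqref{e:gow} holds whenever
\begin{equation}\label{e:easy}
\chi(1)_p\,|C_G(x)|_p\,|C_G(y)|_p<|G|_p.
\end{equation}
This covers the case where $x$ and $y$ are regular. In large rank we need more.

Let $W$ be a Weyl group with $N(W)$ reflections. For $\Phi\in\Irr(W)$, let $\sfb(\Phi)$ be the least degree in which $\Phi$ occurs in the symmetric algebra of the reflection module, and put $\delta(\Phi)=N(W)-\sfb(\Phi)$. Note that $\sfb(\psi)\le\sfb(\Phi)$ if $\psi$ is a constituent of the restriction of $\Phi$ to a reflection subgroup.

Now let $W$ be the Weyl group of $\bG$, and let $W_x$ be that of $C_{\bG}(x)$. Define $\alpha(x)$ to be the least $\alpha\ge0$ such that
\[
\delta(\psi)\le\alpha\,\delta(\Phi)
\]
for all $\Phi\in\Irr(W)$ and all irreducible constituents $\psi$ of $\Phi|_{W_x}$. Here $\delta(\psi)$ is computed in $W_x$.

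For the rest of this section, either $\bG=\GL_n$ (type $A$), or $\bG$ has connected centre and $\bG'=\mathrm{Spin}_{2m}$ with $m\ge4$ (type $D$). In type $D$ we assume that $x$ and $y$ have odd order. A character $\Phi$ is labelled by a partition of $n$, or by an unordered pair of partitions $\{\lambda,\rho\}$ of total size $m$. Let $\ell=(\ell_1,\ldots,\ell_k)$ list the lengths of all the columns in the label, with $\ell_1$ largest. Put $|\ell|=\sum\ell_j$ and $h(\ell)=|\ell|^2-\sum\ell_j^2$. The standard formulae for $\sfb(\Phi)$ (see \cite[Section 11.4]{Car}) become
\[
\delta(\Phi)=\tfrac12h(\ell)\;\;\mbox{(type $A$)},\qquad \delta(\Phi)=h(\ell)-\min(|\lambda|,|\rho|)\;\;\mbox{(type $D$)}.
\]

\begin{lem}\label{l:alpha}
\begin{itemize}
\item[{\rm (i)}] In type $A$ we have $\alpha(x)\le\mu(x)/n$.
\item[{\rm (ii)}] In type $D$ we have $\alpha(x)\le\mu(x)/(2m-2)$.
\item[{\rm (iii)}] In type $D$, if $1$ is the only repeated eigenvalue of $x$ and has multiplicity $2b$, then $\alpha(x)\le(2b-2)/(2m-2)$.
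\item[{\rm (iv)}] In type $D$, if $\Phi$ has $k\ge2$ columns, then $\delta(\Phi)>(m-1)(k-1)$.
\end{itemize}
\end{lem}

\begin{proof}
In type $D$ we have $h(\ell)\ge m(m-\ell_1)$ and $\min(|\lambda|,|\rho|)\le m-\ell_1$. Hence
\begin{equation}\label{e:delta}
\delta(\Phi)\ge\frac{m-1}{m}h(\ell)\ge(m-1)(m-\ell_1)\ge(m-1)(k-1).
\end{equation}
For $k\ge2$, equality throughout would force $\ell_1=1$ and $\min(|\lambda|,|\rho|)=m-1$, which is impossible. This proves (iv).

The character $\Phi$ occurs in the character induced from the sign character of $Y=\prod S_{\ell_j}$, respectively $Y=\prod W(D_{\ell_j})$. By Mackey's formula, $\psi$ contains the sign character of $W_x\cap Y^w$ for some $w\in W$. So $\delta(\psi)$ is at most the number of reflections in $W_x\setminus Y^w$.

The eigenvalues of $x$ (up to inversion, in type $D$) partition the coordinates into blocks, and so does $Y^w$. Let $n_{ij}$ be the size of the intersection of the $i$-th block for $x$ with the $j$-th block for $Y^w$, and put $n_i=(n_{i1},\ldots,n_{ik})$. The Cauchy--Schwarz inequality gives $\sum_i n_{ij}^2/|n_i|\ge\ell_j^2/|\ell|$, so
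\[
\sum_i h(n_i)/|n_i|\le h(\ell)/|\ell|.
\]
A symmetric factor of $W_x$ has $h(n_i)/2$ reflections outside $Y^w$, and $|n_i|\le\mu(x)$. The factor of type $D$ has $h(n_i)$ such reflections, and $2|n_i|\le\mu(x)$. Therefore $\delta(\psi)\le\mu(x)h(\ell)/(2|\ell|)$. This gives (i), and (ii) follows using \eqref{e:delta}.

In (iii) we have $W_x=W(D_b)$, and we may assume $b\ge2$. By the branching rule, it suffices to show that adding a box to a pair of partitions of size $c\ge2$ increases $\delta$ by at least $\delta/(c-1)$. Put $u=c-\ell_1$, so that $h(\ell)\le2u(c-1)-u(u-1)$. The increase is at least $2u$, which is enough, unless the box is added to a longest column lying in the strictly smaller partition. In that case the increase is $2u-1$, and
\[
\delta\le h(\ell)-\ell_1\le(2u-1)(c-1)-(u-1)^2.\qedhere
\]
\end{proof}

Theorem \ref{t:gow} follows from parts (i) and (ii) of the lemma and the next result. Note that the $G$-class of a semisimple element of $\bG'^F$ is a single $\bG'^F$-class, since centralizers in $\bG'$ are connected.

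\begin{prop}\label{p:gow}
Let $x,y,z\in\bG'^F$ be semisimple, with $z$ regular. Assume that $\alpha(x)+\alpha(y)<1$ in type $A$, and that $\alpha(x)+\alpha(y)\le1-1/(2m-2)$ in type $D$. Then $z\in x^Gy^G$.
\end{prop}

\begin{proof}
Let $\chi\in\Irr(G)$ lie in the Lusztig series of $t\in G^*$. Let $W_t\le W$ be the Weyl group of the connected group $C_{\bG^*}(t)$. We recall what we need from Lusztig \cite[(4.23), (4.26)]{Lus}. There is a family $\mathcal F\subseteq\Irr(W_t)$ and an integer $c\ge0$ such that
\begin{equation}\label{e:lus}
\la\chi,R_{T_w}(t)\ra=\sum_{\varphi}\gamma_\varphi\,\tilde\varphi(w\tau)\quad(w\in W_t),\qquad v(\chi(1))=\sfa-c\,v(2).
\end{equation}
Here $\tau$ is the automorphism of finite order induced by $F$, the sum is over the $\tau$-stable $\varphi\in\mathcal F$, and $\tilde\varphi$ is an extension of $\varphi$. Moreover, $\gamma_\varphi=\pm2^{-c}$ and $\sfa=\min_{\varphi\in\mathcal F}\sfb(\varphi)$. Factors of $W_t$ of type $A$ contribute nothing to $c$. A family of type $D$ whose symbols have $2j+2$ unrepeated entries contributes $j$. Put $\Delta=N(W)-\sfa$, so $\Delta>0$ unless $\chi$ is a Steinberg twist. We claim that
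\begin{equation}\label{e:val}
v(\chi(x))\ge N(W_x)-\alpha(x)\Delta-c\,v(2).
\end{equation}

The centralizer $\mathbf C=C_{\bG}(x)$ is a Levi subgroup, so it has connected centre and we may view $\mathbf C^*$ as a subgroup of $\bG^*$. Put $C=\mathbf C^F$. The Deligne--Lusztig formula for semisimple elements \cite[Section 7.5]{Car} reads
\[
\chi(x)=\frac1{|C|_p}\sum_{(\mathbf T,\theta)}\varepsilon_{\mathbf C}\varepsilon_{\mathbf T}\,\theta(x)\la\chi,R_{\mathbf T}^{\bG}\theta\ra,
\]
where $\mathbf T$ runs over the $F$-stable maximal tori of $\mathbf C$. Sort the pairs $(\mathbf T,\theta)$ by geometric conjugacy in $\mathbf C$. On each class $\theta(x)$ is constant, since $x\in Z(\mathbf C)$. It suffices to prove the bound \eqref{e:val} for the contribution of one class.

A class with nonzero contribution corresponds to an element of $C^*$ conjugate to $t$, which we may take to be $t$ itself. Let $W'=W_x\cap W_t$ be the Weyl group of $\mathbf D=C_{\mathbf C^*}(t)$, and let $\bigoplus A_i$ be its graded coinvariant algebra. Then $\varepsilon_{\mathbf D}\varepsilon_{\mathbf T_w}|D:T_w|_{p'}=\sum_iq^i\operatorname{tr}(w\tau,A_i)$. So, up to a root of unity and the integer factor $|C^*:D|_{p'}$, the contribution equals
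\begin{equation}\label{e:trace}
\frac1{|W'|}\sum_{w\in W'}\la\chi,R_{T_w}(t)\ra\sum_iq^i\operatorname{tr}(w\tau,A_i)
=\sum_{\varphi,\,i}\gamma_\varphi\,q^i\operatorname{tr}\big(\tau,(\tilde\varphi\otimes A_i)^{W'}\big).
\end{equation}
Each trace on the right is an algebraic integer. Suppose that the trace indexed by $(\varphi,i)$ is nonzero. Then some constituent of $\varphi|_{W'}$ occurs in degree $i$ of the symmetric algebra, so it lies under some $\psi\in\Irr(W_x)$ with $\sfb(\psi)\le i$. By Mackey's formula, some $\Phi\in\Irr(W)$ lies over both $\psi$ and $\varphi$. Now $\sfb(\Phi)\ge\sfb(\varphi)\ge\sfa$, and thus
\[
N(W_x)-i\le\delta(\psi)\le\alpha(x)\delta(\Phi)\le\alpha(x)\Delta.
\]
This proves \eqref{e:val}.

By \eqref{e:lus} and \eqref{e:val}, the left hand side of \eqref{e:gow} exceeds the right hand side by at least
\[
(1-\alpha(x)-\alpha(y))\Delta-c\,v(2).
\]
If $\Delta>0$, this is positive unless perhaps $p=2$ and $c\ge1$. In that case $t$ has odd order, so $W_t$ has only one factor of type $D$. It remains to show that $\Delta>(2m-2)c$.

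Consider a reduced special symbol of type $D$ with $2c+2$ unrepeated entries. Its two rows interlace, and have length $l$, say. One row yields $l$ nonzero parts. If the other yields $j\ge1$ zero parts, then interlacing forces $j-1$ entries to be repeated. So $2c+2\le2l-2(j-1)$, and the number of nonzero parts is $2l-j\ge2c+1$. The last inequality also holds if $j=0$.

Tensoring with the sign character transposes labels and permutes the families, preserving $c$. So some $\varphi\in\mathcal F$ has at least $2c+1$ columns in its type $D$ component. Any $\Phi\in\Irr(W)$ lying over $\varphi$ has at least as many columns. Lemma \ref{l:alpha}(iv) now gives $\Delta\ge\delta(\Phi)>(2m-2)c$, and we conclude by Lemma \ref{l:gow}.
\end{proof}

\section{Exceptional groups}\label{s:excep}

Let $G=\bG^F$ be exceptional, with $\bG$ simply connected. By Lemma \ref{l:small} we may exclude $G_2(3)$, $G_2(4)$ and ${}^2F_4(2)'$. Write $\Phi_k$ for the $k$-th cyclotomic polynomial evaluated at $q$. We use the following result of Guralnick and Malle \cite[Proposition 2.11]{GM1}, \cite[Theorem 2.1]{GM2}, which builds on work of Weigel.

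\begin{thm}\label{t:tori}
There are regular semisimple elements $z_1,z_2\in G$ that generate, modulo $Z(G)$, maximal tori $T_1,T_2$ with the orders in Table \ref{tab:tori}. Their maximal overgroups have the types shown there. The only further overgroups are ${}^2F_4(2)$ and $\mathrm L_4(3).2$ for $z_1\in F_4(2)$, and $F_4(2)$ and $\mathrm{Fi}_{22}$ for $z_2\in{}^2E_6(2)$.
\end{thm}

\begin{table}[h]
\small
\[
\begin{array}{llll}\hline
G&|T_1|,\ |T_2|&\mbox{overgroups of }z_1&\mbox{overgroups of }z_2\\ \hline
{}^2B_2(q)&q\pm\sqrt{2q}+1&T_1.4&T_2.4\\
{}^2G_2(q)&q\pm\sqrt{3q}+1&T_1.6&T_2.6\\
{}^2F_4(q)&\Phi_3\pm\sqrt{2q}\,\Phi_2&T_1.12&T_2.12\\
G_2(q)&\Phi_3,\ \Phi_6&\SL_3(q).2&\SU_3(q).2\\
{}^3D_4(q)&\Phi_{12},\ -&T_1.4&-\\
F_4(q)&\Phi_{12},\ \Phi_8&{}^3D_4(q).3&\mathrm{Spin}_9(q)\\
E_6^\e(q)&q^6+\e q^3+1,\ (q^2+\e q+1)\Phi_{12}&\SL_3^\e(q^3).3&(q^2+\e q+1).{}^3D_4(q).3\\
E_7(q)&\Phi_2\Phi_{18},\ \Phi_1\Phi_9&{}^2E_6(q).(q+1).2&P_7,\ E_6(q).(q-1).2\\
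E_8(q)&\Phi_{30},\ \Phi_{15}&T_1.30&T_2.30\\ \hline
\end{array}
\]
\caption{Tori and their maximal overgroups}\label{tab:tori}
\end{table}

Let $N$ be the number of positive roots, and define $A$ and $B$ as follows:
\[
\begin{array}{c|cccccc}
&G_2&{}^3D_4&F_4&E_6^\e&E_7&E_8\\ \hline
N&6&12&24&36&63&120\\
A&1&3&4&6&13&20\\
B&3&8&10&16&27&46
\end{array}
\]

\begin{lem}\label{l:cent}
For these six types, $R$ contains an element $x$ with $|C_G(x)|_p\le q^A$. If $G=F_4(q)$ and $r\ge7$, then we can arrange that $|C_G(x)|_p\le q^3$.
\end{lem}

\begin{proof}
First assume $r\ge7$, or $r=5$ and the type is $G_2$ or ${}^3D_4$. Let $e$ be the order of $q$ modulo $r$, and let $\mathbf L$ be the centralizer of a Sylow $\Phi_e$-torus. Then $\mathbf L$ is a torus if $e$ is a regular number. Otherwise its semisimple type is $A_1$ (in $E_6^\e$), or one of $A_1$, $A_2$, $A_1^3$ (in $E_7$ or $E_8$). Let $N_0$ be its number of positive roots.

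By \cite[Proposition 13.19]{CE}, $\mathbf L$ is the connected centralizer of the Sylow $r$-subgroup $E$ of $Z(\mathbf L)^F$. So each root outside $\mathbf L$ is trivial on at most $|E|/r$ elements of $E$. By averaging, some $x\in E$ is killed by at most $N_0+(N-N_0)/r$ positive roots. This gives the stated bounds.

The group $G_2(q)$ has an element of order $3$ with centralizer of type $A_1T_1$. Its centralizer in $D_4$ has type $A_1^3T_1$. For $r=5$ in $E_8$, take an element with centralizer of type $A_4A_4$.

In the remaining cases, take $x\in\mathrm{Spin}_9(q)\le F_4(q)\le G$ of odd order, with characteristic polynomial $X^9-1$ if $r=3$ and $(X^5-1)(X-1)^4$ if $r=5$. Of the weights of the $52$- and $26$-dimensional Weyl modules for $F_4$, exactly $6$ and $4$ are trivial on $x$ if $r=3$, and exactly $12$ and $6$ if $r=5$. The adjoint characters of $E_6$, $E_7$ and $E_8$ restrict to $F_4$ as $52+26$, $52+3\cdot26+3$ and $52+7\cdot26+14$. So for $r=3$ the centralizers in $F_4,E_6,E_7,E_8$ have $1,2,7,20$ positive roots. For $r=5$ the centralizers in $F_4,E_6,E_7$ have $4,6,13$.
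\end{proof}

\begin{prop}\label{p:exprod}
Each $z_i$ is the product of an $r$-element and an $s$-element, except possibly for $z_2$ when $G=F_4(q)$, $q$ is odd and $\min(r,s)\le5$.
\end{prop}

\begin{proof}
We check the hypothesis of Lemma \ref{l:gow}. In ${}^2B_2(q)$ and ${}^2G_2(q)$, all nontrivial semisimple elements of odd order are regular, so \eqref{e:easy} holds.

Let $G={}^2F_4(q)$. A nontrivial semisimple element $x$ has $|C_G(x)|_2\le q^3$, and $|C_G(x)|_2\le q^2$ unless $x$ has order $3$ (see \cite{Shi}). By \cite[Section 13.9]{Car}, each $\chi\ne\St$ has $\chi(1)_2\le q^5$, apart from two characters of degree $q^6\sqrt{q/2}\,(q^2-1)(q^3+1)$. Since $|G|_2=q^{12}$, \eqref{e:easy} can fail only for these two characters, and only if $r=s=3$. But they have $3$-defect zero, so they vanish at $x$ in that case.

For the other types, choose $x$ and $y$ by Lemma \ref{l:cent}. We use the unipotent degrees in \cite[Section 13.9]{Car} and the Jordan decomposition of characters (see \cite{DM} for ${}^3D_4$). These show that each $\chi\ne\St$ has $\chi(1)_p\le q^{N-B}$, apart from the following:
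\begin{itemize}
\item[(a)] the character of $F_4(q)$, $q$ odd, of degree $q^{16}\Phi_3\Phi_6\Phi_{12}$;
\item[(b)] the unipotent character $\phi_{27,37}$ of $E_7(q)$, whose degree is divisible by $\Phi_9\Phi_{18}$;
\item[(c)] in types ${}^3D_4$, $E_6^\e$, $E_7$ and $E_8$, the unipotent character $\chi_0$ labelled by the product $\varphi$ of the reflection and sign characters of $W$. Here $N-v(\chi_0(1))=5,11,17,29$, respectively.
\end{itemize}
As $2A<B$, only these can violate \eqref{e:easy}. The character in (a) has defect zero for a prime dividing $|z_1|$, so it vanishes at $z_1$. It satisfies \eqref{e:easy} if $r,s\ge7$. Similarly, the character in (b) vanishes at $z_1$ and $z_2$.

In (c), $\varphi$ forms a family on its own. Only $\theta=1$ contributes to the Deligne--Lusztig formula, so $\pm\chi_0(x)$ is given by \eqref{e:trace} with $W'=W_x$ and the single coefficient $\gamma_\varphi=1$. Each constituent $\psi$ of $\varphi|_{W_x}$ is either the sign character, or its product with the reflection character of a component of $W_x$. So $\delta(\psi)$ is $0$ or the largest exponent of that component. Since $N(W_x)\le A$, we get $N(W_x)-v(\chi_0(x))\le2,3,5,7$ in the four cases. The same holds for $y$, and \eqref{e:gow} follows.
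\end{proof}

\begin{thm}\label{t:ex}
Theorem \ref{t:main} holds for the exceptional groups.
\end{thm}

\begin{proof}
Proposition \ref{p:exprod} lets us choose $R$ and $S$ with $z_i\in H$. Then $H=G$ if every maximal overgroup of $z_i$ has index divisible by $r$. For ${}^2B_2$, ${}^2G_2$, ${}^2F_4$, $G_2$ and $E_8$, Table \ref{tab:tori} shows that this holds for some $i$. For $E_6^\e$ it holds for $z_1$, unless $r>3$ divides $q^6+\e q^3+1$, and then it holds for $z_2$.

Let $G=F_4(q)$. The two indices are $q^{12}(q^4-1)(q^8-1)/3$ and $q^8(q^8+q^4+1)$. For $q>2$ we use $z_1$ if $r$ or $s$ divides $q^8-1$. Otherwise $r,s\ge7$ and we use $z_2$. For $q=2$ we can use $z_2$ unless $r,s\in\{5,17\}$, a case covered by Lemma \ref{l:small}.

Let $G=E_7(q)$. If $r$ or $s$ divides $q+1$, we use $z_2$. Otherwise take $z_1\in H$. If $H\ne G$, then $H$ lies in the normal subgroup ${}^2E_6(q)$ of the overgroup of $z_1$, because its index $2(q+1)$ is prime to $rs$. But $z_1$ is not in this subgroup.

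Finally, let $G={}^3D_4(q)$. We can use $z_1$ unless $r$ and $s$ both divide $\Phi_{12}$. Then $R$ and $S$ contain regular elements. By Gow's theorem we may assume that $H$ contains an element of order $(q^3-1)(q+1)$. The maximal subgroups of order divisible by $r$ are $T_1.4$ and subfield subgroups \cite[Table 8.51]{BHR}, and none of them has such an element.
\end{proof}

\section{Classical groups}\label{s:class}

Let $V$ be the natural module, of dimension $n$, and put $d=(2,q-1)$. We use Aschbacher's description of the maximal subgroups \cite{KL}, and the tables in \cite[Chapter 8]{BHR} for $n\le12$. Let $\Phi_k^*(q)$ be the largest divisor of $q^k-1$ that is prime to $q^j-1$ for all $j<k$. The next two theorems collect further results from the literature.

\begin{thm}[{\cite[Lemma 2.1, Theorem 2.2]{GM1}}]\label{t:ppd}
Let $k\ge3$.
\begin{itemize}
\item[{\rm (i)}] We have $\Phi_k^*(q)\le k+1$ only if $q=2$ and $k\in\{4,6,10,12,18\}$, or $(q,k)\in\{(3,4),(3,6),(5,6)\}$. Otherwise $\Phi_k^*(q)>2k+1$, unless $q=2$ and $k\in\{3,8,20\}$, or $q=4$ and $k\in\{3,6\}$.
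\item[{\rm (ii)}] Suppose $k>n/2$ and $k\ne4,6$. Let $X\le\GL_n(q)$ be irreducible, containing an element whose order divides $\Phi_k^*(q)$ and exceeds $2k+1$. Then $X$ contains $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$, or preserves an extension field structure of degree dividing $(n,k)$, or normalizes $\GL_n(q_0)$ for a proper subfield $\mathbb F_{q_0}$.
\end{itemize}
\end{thm}

\begin{thm}\label{t:S}
Let $G$ be a simple symplectic or orthogonal group with $n>10$. Let $M$ be a maximal subgroup in the collection $\mathcal S$, whose socle is not $A_{n+1}$ or $A_{n+2}$ acting on the fully deleted permutation module.
\begin{itemize}
\item[{\rm (i)}] We have $|M|<q^{3n}$. If $G$ is symplectic or $n$ is odd, then $|M|<q^{2n+4}$ unless $n=56$ \cite[Theorems 4.1, 4.2]{Lie}.
\item[{\rm (ii)}] No nontrivial element of $M$ has an eigenspace of codimension at most $2$ \cite[Theorem 7.1]{GS}.
\item[{\rm (iii)}] $G$ has fewer than $2n^{5.2}+n\log\log q$ classes of maximal subgroups \cite{Has}.
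\end{itemize}
\end{thm}

We also recall the structure of $R$ when $G$ is symplectic or orthogonal and $m=\lfloor n/2\rfloor$ (see \cite{Weir} and \cite[Section 4.10]{GLS}). Let $f$ be the order of $q^2$ modulo $r$. Then $r\ge2f+1$, and $r$ divides $q^f-\eta$ for some $\eta=\pm1$, with $f$ odd if $\eta=1$. There is a decomposition
\[
V=V_1\perp\cdots\perp V_a\perp V_0,\qquad \dim V_i=2f\;\;(i\ge1),\qquad m=af+b.
\]
Here $0\le b\le f$, and $b=f$ can occur only for even dimensional orthogonal groups. The group $R$ has a unique elementary abelian subgroup $E=\la u_1,\ldots,u_a\ra$ of maximal rank, where $[V,u_i]=V_i$ and $u_i$ has distinct eigenvalues on $V_i$. If $\eta=-1$, then $u_i$ is irreducible on $V_i$. If $\eta=1$, then $V_i$ is the sum of two non-isomorphic totally singular irreducible submodules.

\subsection{Symplectic and odd dimensional orthogonal groups}\label{s:BC}

Let $G=\PSp_{2m}(q)$, or $G=\Omega_{2m+1}(q)$ with $q$ odd. Write $[m]=|\Sp_{2m}(q)|$, so $|G|=[m]/d$. Since $N_G(R)$ normalizes $E$, we have $|N_G(R):R|\le\nu/d$, where
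\begin{equation}\label{e:nu}
\nu=\big((2f(q^f-\eta))^a\,a!\big)_{r'}\,[b]\le q^{m-b}\,(a!)_{r'}\,[b].
\end{equation}
Assume for now that $m\ge3$, and write $\sigma(r)=\sigma_1+\sigma_2$. Here $\sigma_1$ is the contribution of the subspace stabilizers, together with the subgroups $\Or_{2m}^\pm(q)$ when $q$ is even.

\begin{prop}\label{p:BC1}
We have $\sigma_1<0.7$, except that for $G=\Sp_6(2)$ we only claim $\sigma_1<0.8$.
\end{prop}

\begin{proof}
An $E$-invariant subspace is the sum of a subspace of $V_0$ and some irreducible summands of the $V_i$. So if $R$ fixes a totally singular $k$-space or a nondegenerate $2k$-space, then $k=jf+i$ for unique $0\le j\le a$ and $0\le i\le b$. We use the following inequality for Gaussian coefficients, valid when $t^{f^2}\ge4$:
\begin{equation}\label{e:gauss}
\binom aj^2\binom bi_t^2\le\binom mk_t.
\end{equation}
Indeed, the Vandermonde identity gives $\binom mk_t\ge t^{jf(b-i)}\binom{af}{jf}_t\binom bi_t$. If $j\ge1$, the first factor is at least $\binom bi_t$ and the second is at least $4^{j(a-j)}\ge\binom aj^2$. If $j=0$, replace $k$ by $m-k$.

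\emph{Totally singular $k$-spaces.} There are $I(m,k)=\binom mk_q\prod_{l=m-k+1}^m(q^l+1)$ of these. At most $2^j\binom ajI(b,i)$ are fixed by $R$, and $j\ge1$ occurs only if $\eta=1$. Recall that $m\ge2b+1$. If $j=0$, the term in \eqref{e:sigma} is at most
\[
\prod_{l=0}^{k-1}\frac{(q^{2b-2l}-1)^2}{q^{2m-2l}-1}\le q^{-k(k+1)}.
\]
If $j\ge1$, then \eqref{e:gauss} and the inequalities $(q^{b-l}+1)^2\le q^{m-l}+1$ for $0\le l<i$ bound it by
\[
4^jq^{-jf(m-k)-jf(jf+1)/2}.
\]
For $f\ge3$ this is at most $2^{-4}8^{k-m}$, and these terms add up to less than $1/14$. For $f=1$ we have $q\ge4$ and $b=0$, and the sum is at most $m4^{1-m}\le3/16$. So the total contribution is less than $0.338$ if $q=2$, and less than $0.19$ if $q\ge3$.

\emph{Nondegenerate $2k$-spaces, symplectic case.} Here $k<m/2$. There are $J(m,k)=q^{2k(m-k)}\binom mk_{q^2}$ such spaces, and $R$ fixes at most $\binom ajJ(b,i)$. By \eqref{e:gauss} the term is at most $q^{-2D}$, where $D=k(m-k)-2i(b-i)$. If $j=0$, then $D\ge k(k+1)$. If $j\ge1$, then $k\ge2i+1$ and $m-k\ge b-i$, so $D\ge m-k$. In both cases $D\ge k+1$, and the total is at most $1/(q^4-q^2)$.

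\emph{Quadratic forms, $q$ even.} There are $q^m(q^m\pm1)/2$ forms of each type. An $E$-invariant form is determined by its restriction to $V_0$. So the two types contribute at most
\[
\frac{q^{2b}(q^{2b}+1)}{q^m(q^m-1)}.
\]
For $q=2$ this is at most $5/14$, and at most $17/62$ if $m\ge4$. For $q\ge4$ it is less than $0.07$. Adding the three estimates proves the result for symplectic groups.

\emph{Nondegenerate $2k$-spaces, orthogonal case.} Here $1\le k\le m$ and $q\ge3$. There are $J(m,k)q^k(q^k\pm1)/2$ spaces of each type, and the same formula counts the $2i$-spaces in $V_0$. So the two types contribute at most
\[
q^{-2D}\,\frac{q^{2i}(q^{2i}+1)}{q^k(q^k-1)}=q^{-2(D+k-2i)}\,\frac{1+q^{-2i}}{1-q^{-k}}.
\]
This is at most $\frac53\,9^{-k^2}$ if $j=0$, at most $\frac53\,9^{k-m-1}$ if $i,j\ge1$, and at most $3\cdot9^{-m}$ if $i=0$. The total is less than $0.43$, which completes the proof.
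\end{proof}

\begin{prop}\label{p:BC2}
We have $\sigma_2<0.3$, and $\sigma_2<0.01$ if $G=\Sp_6(2)$.
\end{prop}

\begin{proof}
We treat three groups using \cite{Atlas}. For $\Sp_6(2)$ only $r=7$ contributes, and $\sigma_2=1/120+1/960$. For $\Omega_7(3)$ the indices are $1080^2$, $3159^2$, $12636^2$ and $28431$, and $n(M,R)\le6$. For $\Sp_8(2)$ they are $13056$, $24192$, $45696$ and $19353600$. These are all divisible by $3$, while $\nu\le36$ for $r>3$. In each case the bound follows. For the other groups we use \eqref{e:count}, which gives
\[
\sigma_2\le\frac{\nu^2}{d[m]}\sum|M|,
\]
summing over the relevant classes of subgroups that contain a conjugate of $R$.

Let $m=3$, and consult \cite{BHR}. If $f=2$, then $\nu^2/[3]<q^{-11}$. Here $M$ is a subfield subgroup of odd degree, or $r=5$ and $M$ is one of $A_5$, $S_5$, $\mathrm J_2$, $\Sp_6(2)$, $2^6.A_7$, $2^6.S_7$. In all cases $\sum|M|<q^9$, so $\sigma_2<q^{-2}$.

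If $f=1$ or $3$, then $\nu<1.2q^3$. The subgroups other than $G_2(q)$ have total order less than $2q^{11}$, and so contribute less than $3.4q^{-4}$. The $d$ classes of subgroups $G_2(q)$ matter only if $f=3$ and $q\ge4$. Then $\nu\le q^3$, and they contribute at most $q^3/(q^4-1)<0.26$. This settles $m=3$.

Now let $m\ge4$ and put $\beta=\lfloor(m-1)/2\rfloor$. Then $\nu\le q^{m-\beta}[\beta]$. For $a=1$ this is immediate from \eqref{e:nu}, as $b\le\beta$. For $a\ge2$ it follows from \eqref{e:nu} together with $b\le(m-2)/3$ and $a\le m/(b+1)$; when $(m,q,r)=(4,4,5)$, use the exact value $\nu=384$. Since $(1-q^{-2})^2\le\prod_{l\ge1}(1-q^{-2l})$, we obtain
\[
\sigma_2\le\frac1{dq^{\kappa}}\sum|M|,\qquad
\kappa=2m^2-m-4\beta^2=\begin{cases}m^2+m-1&\mbox{if $m$ is odd,}\\ m^2+3m-4&\mbox{if $m$ is even.}\end{cases}
\]

There are at most $d$ classes of subfield subgroups of each prime degree $k$, and these have order less than $q^{(2m^2+m)/k}$. They occur only for $q\ge4$, and they contribute less than $1.1q^{-3/2}<0.14$. The subgroups of type $\Sp_m(q)\wr S_2$ and $\Sp_m(q^2)$, for $m$ even, have order less than $2q^{m^2+m}$. Those of type $\GL_m^\pm(q)$, for $q$ odd, have order less than $2q^{m^2}$. These four classes contribute less than $0.03$, and less than $0.02$ if $q=2$.

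Consider the remaining classes. If $m=4$ or $5$, then by \cite{BHR} there are fewer than $30$ of them, and $|M|\le q^{18}$ or $q^{22}$, respectively. If $m\ge6$, then by \cite[Section 3.5, Chapter 4]{KL} at most $4m$ of them are geometric, and these have $|M|\le q^{m^2-3}$. At most four classes come from fully deleted permutation modules. By Theorem \ref{t:S}, the sum of the orders is therefore at most
\[
4mq^{m^2-3}+4(n+2)!+(2n^{5.2}+n\log\log q)q^{2n+4},
\]
with $q^{3n}$ in place of $q^{2n+4}$ if $n=56$. So the remaining classes contribute less than $0.03$ if $q\ge3$. They contribute less than $0.275$ if $q=2$, the worst case being $m=7$. The result follows.
\end{proof}

\begin{thm}\label{t:BC}
Theorem \ref{t:main} holds for $\PSp_{2m}(q)$ and $\Omega_{2m+1}(q)$ with $m\ge2$.
\end{thm}

\begin{proof}
We show that $\sigma(r)<1$. By the two propositions and Lemma \ref{l:small}, we may assume that $G=\PSp_4(q)$ with $q\ge4$. The maximal subgroups are listed in \cite{BHR}.

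The two parabolic classes have index $q^3+q^2+q+1$, and $n(M,R)\le4$. There are four reductive classes of maximal rank, of index at least $q^2(q^2-1)/2$. They satisfy $n(M,R)\le2$. Indeed, for $q$ odd they are stabilizers of nondegenerate subspaces in $\Omega_5(q)$, and for $q$ even they are the groups $\Or_4^\pm(q)$ and their images under a graph automorphism.

The other classes have total order less than $1.2dq^5$, and \eqref{e:nu} gives $\nu<1.3q^2$. So for $q\ge5$ we get $\sigma(r)<32/156+16/300+2.2/q<1$. For $q=4$ we have $\nu\le8$, and $\sigma(r)\le32/85+16/120+64/1360<1$.
\end{proof}

\subsection{Even dimensional orthogonal groups}\label{s:D}

Let $G=\Omega_{2m}^\e(q)$ with $m\ge4$.

\begin{lem}\label{l:Dx}
Some $x\in R$ has $\alpha(x)\le(m-2)/(2m-2)$. If $f\ge2$, we may take $x=u_1\cdots u_a$.
\end{lem}

\begin{proof}
Suppose $f\ge2$. If $a=1$, then $2b\le m$, and either $x$ is regular or Lemma \ref{l:alpha}(iii) applies. If $a\ge2$, then $\mu(x)\le\max(a,2b)\le m-2$ and Lemma \ref{l:alpha}(ii) applies.

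Now let $f=1$, so $a\ge m-1$. It suffices to find $x$ with $\mu(x)\le m-2$. Let $\omega$ be a primitive $r$-th root of unity. For $m\ge6$, take $\omega^{\pm1}$ with multiplicity $m-2$ as the nontrivial eigenvalues. For $m\le5$ and $r\ge5$, take $\omega^{\pm1}$ twice and $\omega^{\pm2}$ with multiplicity $m-3$. For $m\le5$ and $r=3$, take each primitive ninth root of unity once and $\omega^{\pm1}$ with multiplicity $m-4$. This last element exists in $(C_3\wr C_3)\times C_3^{m-4}\le R$.
\end{proof}

So by Proposition \ref{p:gow}, any regular semisimple $z\in G$ can be written as $z=xy$, where $x\in R$ and $y\in S$ are as in Lemma \ref{l:Dx}, for a suitable choice of $R$ and $S$. The next lemma imitates the induction used for alternating groups in \cite{BrG}.

\begin{lem}\label{l:ind}
Let $K\cong\Omega_{2m-1}(q)$ be the stabilizer of a nonsingular vector $w$. If $r$ and $s$ divide $|K|$ and $r$ divides $q^m-\e$, then Theorem \ref{t:main} holds for $(G,r,s)$.
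\end{lem}

\begin{proof}
By Theorem \ref{t:BC} we may choose $R$ and $S$ with $K\le H$. Irreducible maximal subgroups of $G$ have order less than $|K|$ (see \cite{BHR,KL,Lie}), apart from the groups $\mathrm{Spin}_7(q)$ when $m=4$. These are perfect of order $d|K|$ and do not contain $K$. So the stabilizer of $\la w\ra$ is the only maximal overgroup of $K$. Its index is divisible by $r$, whence $H=G$.
\end{proof}

\begin{lem}\label{l:Dover}
Let $m\ge5$, and let $k\ge8$ be even with $m<k<2m$. Suppose $H\ne G$ is irreducible and contains an element of order $\Phi_k^*(q)$. If $q=2$, assume also that $\dim[V,g]=2$ for some $g\in H$. Then either
\begin{itemize}
\item[{\rm (i)}] $H$ preserves an $\mathbb F_{q^t}$-structure on $V$, for a prime $t$ dividing $(2m,k)$; or
\item[{\rm (ii)}] $q=2$ and $H\le S_c$ acts on the fully deleted permutation module, with $c\le2m+2$.
\end{itemize}
If {\rm (i)} holds with $k=2m-2$, then either $\e=+$, $m$ is even and $H\le\GU_m(q)$, or $q$ is odd and every element of $H$ has the eigenvalue $1$.
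\end{lem}

\begin{proof}
For $q>2$, apply Theorem \ref{t:ppd}. Subfield subgroups are excluded by a primitive prime divisor of $q^k-1$ with respect to $p$. For $q=2$, the main theorem of \cite{GPPS} shows that an irreducible maximal subgroup of order divisible by $\Phi_k^*(2)$ either is as in (i) or lies in $\mathcal S$. In the latter case (ii) holds, by Theorem \ref{t:S}(ii) if $m\ge6$ and by \cite{BHR} if $m=5$.

If $k=2m-2$ in (i), then $t=2$. So $H$ is linear over $\mathbb F_{q^2}$, and lies in $\GU_m(q)$ or $\mathrm{SO}_m(q^2)$. The order of the first group is divisible by $\Phi_k^*(q)$ only for even $m$, and that of the second only for odd $m$. In the second case, irreducibility forces $q$ to be odd.
\end{proof}

\begin{thm}\label{t:Dplus}
Theorem \ref{t:main} holds for $\mathrm P\Omega_{2m}^+(q)$ with $m\ge4$.
\end{thm}

\begin{proof}
If $m$ is even, then $|G|$ and $|K|$ have the same prime divisors. So by Lemma \ref{l:ind} we may assume in this case that $rs$ is prime to $q^m-1$. Together with Lemma \ref{l:small}, this disposes of $\Omega_8^+(2)$.

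Write $V=U_1\perp U_2$, with both summands of minus type and $\dim U_1=2$. Let $z=z_1\perp z_2$, where $z_1$ generates $\Omega(U_1)$, and $z_2$ is irreducible of order the largest divisor of $q^{m-1}+1$ prime to $q+1$. If $(m,q)=(4,5)$, take instead $z=-(1\perp z_2)$ with $z_2$ irreducible of order $63$. Then $z$ is regular, and it has the following property:
\begin{equation}\label{e:star}
\mbox{however the eigenvalues are listed as $t_1^{\pm1},\ldots,t_m^{\pm1}$, no $t_i$ is $1$ and $t_1\cdots t_m\ne1$.}
\end{equation}
This holds because $|z_1|>1$ is prime to $|z_2|$. In the special case it holds because $\pm1\pm5^2\pm5^4\not\equiv0\pmod{63}$.

We first arrange that $H$ is irreducible and contains $z$. If $rs$ is prime to $q+1$, take any $H$ containing $z$. Were $H$ reducible, it would fix a nonzero subspace of $U_1$. It would act trivially there, since $|\Or_2^-(q)|=2(q+1)$, contradicting \eqref{e:star}.

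Otherwise $m$ is odd and we may assume that $r$ divides $q+1$. Then $U_1$ and $U_2$ are the only proper nonzero $z$-invariant subspaces. Choose $x$ of order $r$ with eigenvalues $\omega^{\pm1}$ of multiplicity $m-1$, so that $C_V(x)$ is a $2$-space of plus type. Choose $y$ as in Lemma \ref{l:Dx}. Since $\alpha(x)\le1/2$, Proposition \ref{p:gow} still allows us to assume $z=xy$. If $x$ fixes $U_1$, then $U_1\le[V,x]$. The subgroup $\SU_{m-1}(q)$ of $C_G(x)$ is irreducible on $[V,x]$ and is generated by its $r$-elements. So one of these, say $u$, moves $U_1$. Taking $R\ge\la x,u\ra$ makes $H$ irreducible.

Suppose $H\ne G$. If $H\le\GU_m(q)$, then $m$ is even and so $H\le\SU_m(q)$, contrary to \eqref{e:star}.

Let $m\ge5$. By \eqref{e:star}, we are in case (ii) of Lemma \ref{l:Dover}. Comparing eigenvalues, $z$ is the product of disjoint cycles of lengths $3$ and $|z_2|=2m-1$. So $c=2m+2$. But $A_{2m+2}$ fixes a quadratic form on $V$ only for odd $m$, and then $|z_2|=2^{m-1}+1>2m-1$. This is a contradiction.

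Let $m=4$. By \cite[Lemma 2.9]{GM1}, the irreducible maximal overgroups of $z$ are normalizers of $\SU_4(q)$, of $\mathrm{Spin}_7(q)$, or of $\mathrm U_3(q)$ in its adjoint representation, with a few extra cases for $q=3,5$. So apart from those cases, $H$ lies in $\SU_4(q)$, $\mathrm{Spin}_7(q)$ or $\mathrm{PGU}_3(q)$. Semisimple elements of the first two groups satisfy $t_1t_2t_3t_4=1$ for some listing, and those of the third have the eigenvalue $1$. This contradicts \eqref{e:star}. Modulo scalars, the extra cases are $\Omega_8^+(2)$ for $q=3$, and $\Omega_8^+(2)$, $A_{10}$ and ${}^2B_2(8)$ for $q=5$. They are ruled out because $z$ has order $14$, respectively $63$, modulo scalars.
\end{proof}

\begin{thm}\label{t:Dminus}
Theorem \ref{t:main} holds for $\mathrm P\Omega_{2m}^-(q)$ with $m\ge4$.
\end{thm}

\begin{proof}
First arrange that $H$ contains an irreducible element of order $(q^m+1)/d$. By \cite{Ber} (see also \cite[Lemma 2.10]{GM1}), its maximal overgroups have type $\GU_m(q)$ with $m$ odd, or type $\Or_{2m/t}^-(q^t)$ with $t<m$ a prime divisor of $m$.

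Suppose $H\ne G$. In the unitary case, the determinant of our element has order $(q+1)/d>1$. So $r$ or $s$ divides $q+1$. In the orthogonal case, $u_1$ is $\mathbb F_{q^t}$-linear, since otherwise $t=r$ and $2f=2m-2m/r>r-1$. Then $[V,u_1]$ has even dimension over $\mathbb F_{q^t}$, so $t$ divides $f$. The same applies to $s$. We may therefore assume one of the following:
\begin{itemize}
\item[(a)] $m$ is odd and $r$ divides $q+1$;
\item[(b)] $m$ is composite and $rs$ is prime to $q^2-1$. If $(m,q)=(4,2)$, then $r,s\in\{5,17\}$.
\end{itemize}
In (a), Lemma \ref{l:ind} allows us to assume that $s$ does not divide $|K|$. Then $S$ is irreducible.

Suppose that (a) holds, or that $q\ge3$. Choose $H$ afresh to contain the regular element $z=z_1\perp z_2\in G$. Here $z_1$ generates $\mathrm{SO}_2^+(q)\cong C_{q-1}$, and $z_2$ is irreducible of order $q^{m-1}+1$ on the complement. In (b), $H$ acts trivially on any invariant subspace of dimension at most $2$, whereas $z$ has no eigenvalue $1$. So $H$ is irreducible in both cases.

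If $m\ge5$, then Lemma \ref{l:Dover} gives $H=G$. (For $q=2$ we have $r=3$, so we can take $g=u_1$, and case (ii) is excluded because $2^{m-1}+1>2m+2$.) If $m=4$, the irreducible maximal subgroups are $\Omega_4^-(q^2).2$, subfield subgroups, and $\mathrm L_3^\pm(q)$ in the adjoint representation \cite{BHR}. The order and the eigenvalues of $z$ exclude them all.

We are left with case (b) for $q=2$. If $m=4$, take $z\in H$ of order $21$. Its only maximal overgroup of order divisible by $5$ or $17$ is $(3\times A_8).2$. So $H\ne G$ would give $z\in H\le A_8$, which is false.

Now let $m\ge6$. Write $V=U_1\perp U_2\perp U_3$, with summands of minus type and of dimensions $2$, $4$ and $2m-6$. Let $z=z_1\perp z_2\perp z_3$, where the $z_i$ are irreducible of orders $3$, $5$ and $\Phi_{2m-6}^*(2)$. For $m=6$ take $|z_3|=9$. Write $z=xy$ with $x,y$ as in Lemma \ref{l:Dx}. Since $r,s\ge5$, the group $\la x,y\ra$ does not fix $U_1$. So if it is reducible, its only proper nonzero invariant subspaces are $U$ and $U^\perp$, where $U=U_2$ or $U=U_1\perp U_2$.

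In that event we may assume that $x$ is nontrivial on $U$, so $r\in\{5,7\}$. Then $a\ge2$ unless $(m,r)=(6,7)$. In this last case $y$ is also nontrivial on $U$, since $z|_U$ is not a $7$-element. Moreover $s\ne7$, since otherwise both $x$ and $y$ would be trivial on $U^\perp$. So $s=5$, and we interchange $r$ and $s$. Thus we may assume $a\ge2$. Now $C_G(x)$ contains $\SU_a(4)$ or $\SL_a(8)$, and $[U,x]$ determines a $1$-space in the natural module of this group. Some $r$-element $u$ of the group moves this $1$-space. Taking $R\ge\la x,u\ra$, we may assume in all cases that $H$ is irreducible.

If $m=6$, then $|z|=45$. The irreducible maximal subgroups have types $\Or_4^-(2)\wr S_3$, $\Or_6^-(4)$, $\Or_4^-(8)$, $A_{13}$, $\mathrm L_2(13)$ and $\mathrm L_3(3)$ \cite{BHR}. None has an element of order $45$.

Otherwise $m\ge8$, each $z_i$ is a power of $z$, and we apply Lemma \ref{l:Dover} with $k=2m-6$. In case (ii), $z$ would have three nontrivial cycles and would move $2m+3$ points, which is too many. In case (i) we have $t\le3$, so $H$ is $\mathbb F_{2^t}$-linear. Since $z_1$ has order $3$ and $\dim[V,z_1]=2$, this forces $t=2$ and $H\le\GU_m(2)$. Then $z_2\in\GU_2(2)$, which has no element of order $5$. Hence $H=G$.
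\end{proof}

\subsection{Linear and unitary groups}\label{s:A}

Let $G=\SL_n^\e(q)$, and let $e=e(r)$ be the order of $\e q$ modulo $r$.

\begin{lem}\label{l:Ax}
Some $x\in R$ has $\alpha(x)<1/2$.
\end{lem}

\begin{proof}
Suppose $e\ge3$, and write $n=ae+b$ with $0\le b<e$. Take $x$ of order $r$ with $a$ blocks of size $e$, each having distinct nontrivial eigenvalues. Then $\mu(x)\le\max(a,b)<n/2$.

Suppose $e\le2$. For each $j\le n/2$, some $x\in R$ has nontrivial eigenvalues $\omega^{\pm1}$, each of multiplicity $j$. If $n\ge5$, choose $n/4<j<n/2$, so that $\mu(x)<n/2$. If $n\le4$, take $j=1$. Then $x$ is regular for $n\le3$. For $n=4$ we have $\alpha(x)\le1/3$, since $N(W_x)=1$ and $\delta(\Phi)\ge3$ unless $\Phi$ is the sign character.
\end{proof}

By Proposition \ref{p:gow}, we can therefore arrange that $H$ contains any given regular semisimple element.

\begin{thm}\label{t:A3}
Theorem \ref{t:main} holds for $\mathrm L_n^\e(q)$ with $n\le3$.
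\end{thm}

\begin{proof}
We use the lists in \cite{BHR}. Let $n=2$. By Lemma \ref{l:small} we may assume $q=8$ or $q\ge11$. An element of order $q+1$ has a unique maximal overgroup, of order $2(q+1)$. So we are done unless $r$ and $s$ divide $q+1$. The case $q=11$ is then in Table \ref{tab:small}. For the other $q$, the maximal overgroups of an element of order $q-1$ have order $q(q-1)$ or $2(q-1)$, and these are prime to $r$.

Let $n=3$, and exclude the groups in Table \ref{tab:small}. An element of order $q^2+\e q+1$ has a unique maximal overgroup, of order $3(q^2+\e q+1)$. This settles the case where $r$ or $s$ divides $q-\e$. Otherwise, take $z\in H$ generating a cyclic maximal torus of order $q^2-1$. Each eigenvalue of $z$ has order divisible by $q-\e>1$, which is prime to $rs$. So $H$ has no $1$-dimensional composition factor on $V$, and hence it is irreducible. No irreducible maximal subgroup has an element of order $q^2-1$, so $H=G$.
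\end{proof}

From now on $n\ge4$. By Lemma \ref{l:small} we may exclude $\SU_4(2)$, $\SU_4(3)$ and $\SU_5(2)$, and we may assume that $3\in\{r,s\}$ if $G=\SU_6(2)$. Let $k$ be the odd number among $n-1$ and $n-2$. We define a regular semisimple element $z=z_1\oplus z_2\in G$, with $z_2$ irreducible of degree $k$, as follows. If $n$ is even, then $|z_2|=q^k-\e$ and $z_1=\det(z_2)^{-1}$, which has order $q-\e$. If $n$ is odd, then $|z_2|=(q^k-\e)/(q-\e)$ and $z_1\in\SL_2^\e(q)$ has order $q+1$.

\begin{lem}\label{l:Aover}
If $H$ is irreducible and contains $z$, then $H=G$.
\end{lem}

\begin{proof}
Suppose $\e=-$ and $n$ is even. By \cite[Lemma 2.6]{GM1}, the only possible irreducible maximal overgroups are, modulo scalars, $A_7<\mathrm U_4(5)$ and $\mathrm M_{22}<\mathrm U_6(2)$. The first has no element of order $63$, and the second has index divisible by $3$.

In the other cases we apply Theorem \ref{t:ppd} over the field of definition of $V$. We use a power of $z$ of order $\Phi_k^*(q)$ if $\e=+$, and of order $\Phi_{2k}^*(q)$ if $\e=-$. This order exceeds $2k+1$ unless $G$ is one of
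\[
\SL_4(4),\ \SL_5(2),\ \SL_5(4),\ \SU_5(3),\ \SU_5(5),\ \SU_7(2),\ \SU_{11}(2).
\]
For these groups, the tables in \cite{BHR} show that no irreducible maximal subgroup has an element of order $|z|$.

Extension field subgroups do not arise, since $(n,k)=1$. As $k>n/2$ is odd, a primitive prime divisor with respect to $p$ excludes subfield, symplectic and orthogonal subgroups. If $\e=+$ and $q=q_0^2$, a primitive prime divisor of $q_0^k-1$ excludes the unitary subgroups.
\end{proof}

\begin{thm}\label{t:A}
Theorem \ref{t:main} holds for $\mathrm L_n^\e(q)$ with $n\ge4$.
\end{thm}

\begin{proof}
If $\e=+$ or $n$ is odd, then $G$ has an irreducible element $z'$ of order $(q^n-\e)/(q-\e)$. By \cite{Ber} (see also \cite[Lemma 2.5]{GM1}), every maximal overgroup $M$ of $z'$ has type $\GL_{n/t}^\e(q^t).t$ for a prime $t$ dividing $n$. The group $R$ contains an element $u$ of order $r$ with $\dim[V,u]=\max(2,e)\le r-1$. If $u\in M$, then either $u$ is linear over the larger field, or $t=r$ and $\dim[V,u]=n-n/r$. So $R\le M$ implies that
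\begin{equation}\label{e:ext}
t\mbox{ divides }\max(2,e),\quad\mbox{or}\quad n=t=r=e+1.
\end{equation}

\emph{Case 1: $n$ is odd.} If $e(r)\le2$ or $e(s)\le2$, take $z'\in H$. Then \eqref{e:ext} shows that $H=G$. Otherwise $rs$ is prime to $q^2-1$, and we take $z\in H$. If $H$ were reducible, it would have a nonzero submodule or quotient of dimension at most $2$, on which the eigenvalues of $z$ come from $z_1$. The group induced by $H$ there embeds in $\GL_2^\e(q)$ or $\GL_1(q^2)$, so it is trivial. But $z_1$ has no eigenvalue $1$. Hence $H=G$ by Lemma \ref{l:Aover}.

\emph{Case 2: $n$ is even and $\e=+$.} Take $z'\in H$, and suppose $H\le M$. By \eqref{e:ext} we have $t\ne r,s$, so $H\le\GL_{n/t}(q^t)$. The determinant of $z'$ over $\mathbb F_{q^t}$ has order $(q^t-1)/(q-1)$, so we may assume that $r$ divides this number. As $r\ne t$, it follows that $e=t$. So $e>1$ divides $n$, and $R$ fixes no $1$-space and no hyperplane. Now choose $H$ afresh to contain $z$. Then $H$ is irreducible and Lemma \ref{l:Aover} applies.

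\emph{Case 3: $n$ is even and $\e=-$.} The only proper nonzero $z$-invariant subspaces are a nondegenerate $1$-space $U$ and $U^\perp$. By Lemma \ref{l:Aover}, it suffices to find $H$ that contains $z$ and moves $U$. If $rs$ is prime to $q+1$, then any $H$ containing $z$ will do, since $z$ is nontrivial on $U$.

Otherwise, say $r$ divides $q+1$. Take $x$ with eigenvalues $\omega^{\pm1}$ of multiplicity $n/2$, so $\alpha(x)\le1/2$. With $y$ as in Lemma \ref{l:Ax}, we may assume $z=xy$. If $x$ fixes $U$, then $U$ lies in an eigenspace of $x$. The special unitary group of this eigenspace contains an $r$-element $u$ that moves $U$, since $(n,q)\ne(4,2)$. We finish by taking $R\ge\la x,u\ra$.
\end{proof}

Together with the cases already known from \cite{BrG,BuG}, Theorems \ref{t:ex}, \ref{t:BC}, \ref{t:Dplus}, \ref{t:Dminus}, \ref{t:A3} and \ref{t:A} cover all finite nonabelian simple groups. This proves Theorem \ref{t:main}, and Corollary \ref{c:main} is the case $r=s$.

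\end{document}
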